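# Sharp stability in Aleksandrov's projection theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** An origin-symmetric convex body in $\mathbb R^n$ is determined by the areas of its shadows. Bourgain and Lindenstrauss, and Campi for $n=3$, proved that this determination is Hölder stable. The exponents known so far are of order $n^{-2}$. We find the optimal ones for all $n\ge3$. For the Hausdorff distance and $L^p$ data, $1\le p<\infty$, the optimal exponent is $\frac{p}{(p+1)(n-1)}$, and it is attained. For uniform data it is $\frac1{n-1}$, and it is not attained. For the symmetric difference and uniform data it is $\frac2n$, and it is attained.

## 1. Introduction

Let $n\ge3$. Write $B$ for the unit ball and $\mathbb S$ for the unit sphere of $\mathbb R^n$. For $R\ge1$, let $\mathcal K(R)$ be the class of origin-symmetric convex bodies $K$ with $R^{-1}B\subset K\subset RB$. We denote by $h_K$, $S_K$ and $|K|$ the support function, the surface area measure and the volume, and by $\delta_H$ the Hausdorff distance. The *brightness function* of $K$ is
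$$b_K(\theta)=\operatorname{vol}_{n-1}(K|\theta^\perp)=\tfrac12\,\mathcal CS_K(\theta),\qquad\text{where}\quad \mathcal C\sigma(\theta)=\int_{\mathbb S}|\theta\cdot v|\,d\sigma(v).$$
It is the support function of the projection body of $K$. Aleksandrov's projection theorem says that $b_K$ determines $K$ among origin-symmetric bodies. The stability problem asks for which $\alpha$ one has
$$\delta_H(K,L)\le C\,\|b_K-b_L\|_{L^p(\mathbb S)}^{\alpha}\qquad\text{for all }K,L\in\mathcal K(R).\tag{1}$$

**Previous results.** In 1988, Bourgain and Lindenstrauss [BL], and independently Campi [Ca] for $n=3$, proved the first such estimates. For $p=2$, inequality (1) holds with every $\alpha<\frac{2}{n(n+4)}$; see [GKM, Proposition 2.2]. This estimate underlies the convergence rates in [GKM] for reconstructing a body from noisy shadow areas. Hug and Schneider [HS] extended the method. Kiderlen [Ki] improved its exponents using the Sobolev regularity of support functions.

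These proofs have two steps. One first bounds a weak distance between $S_K$ and $S_L$, and then uses stability for the Minkowski problem. Böröczky, Machado and Ramos [BMR] recently made the second step sharp, with exponent $\frac1{n-1}$. Each step costs a power of order $1/n$, so the resulting exponents in (1) remain of order $n^{-2}$.

**New results.** Put $\varepsilon_p=\|b_K-b_L\|_{L^p(\mathbb S)}$.

**Theorem 1.** *Let $K,L\in\mathcal K(R)$. With $C$ depending only on $n,R,p$:*

* (a) $\delta_H(K,L)\le C\,\varepsilon_p^{\frac{p}{(p+1)(n-1)}}$ *for* $1\le p<\infty$;
* (b) $\delta_H(K,L)\le C\,\varepsilon_\infty^{\frac1{n-1}}\log(2+1/\varepsilon_\infty)$;
* (c) $|K\triangle L|\le C\,\varepsilon_\infty^{2/n}$.

**Theorem 2.** *There is $R=R(n)$ such that, for all small $\delta>0$, each of the following holds for some pair $K,L\in\mathcal K(R)$:*

* (a) $\delta_H(K,L)\ge c\delta$ *and* $\varepsilon_p\le C\delta^{(n-1)(1+1/p)}$ *for* $1\le p<\infty$;
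* (b) $\delta_H(K,L)\ge c\delta$ *and* $\varepsilon_\infty\le C\delta^{n-1}/\log(1/\delta)$;
* (c) $|K\triangle L|\ge c\delta$ *and* $\varepsilon_\infty\le C\delta^{n/2}$.

Thus, for $p<\infty$, inequality (1) holds for every $R$ if and only if $\alpha\le\frac{p}{(p+1)(n-1)}$. For $p=\infty$ it holds for every $R$ if and only if $\alpha<\frac1{n-1}$. In the classical case $p=2$ the sharp exponent is $\frac2{3(n-1)}$. We do not determine the best power of the logarithm in Theorem 1(b). It lies between $\frac1{n-1}$ and $1$.

**Method.** We start from the idea behind the quantitative Cramér–Wold theorem of Bobkov and Götze [BG]. One-dimensional data control the integral of a plane wave of frequency $z$ by a multiple of $|z|$. So a test function, once truncated and smoothed to a function $F$, costs only $\int|z||\hat F(z)|\,dz$. The brightness function is also one-dimensional data: it lists the first absolute moments of the projections of $S_K$ onto lines.

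We add two ingredients. In Section 2 the smoothing is performed on ellipsoids adapted to the test function, so that both the error and the cost are local. In Section 3 we decompose the Green function of the linearized Minkowski problem into test functions of this kind. This avoids the second loss of a power of order $1/n$. Section 4 integrates the linear estimate, and Section 5 gives the examples.

Throughout, $d=n-1$ and $1/p+1/p'=1$. Constants $c,C>0$ depend only on $n,R,p$ and on any indicated subscript. Functions on $\mathbb S$ are extended $1$-homogeneously when needed. Standard facts about convex bodies are in [S].

## 2. Localized Fourier smoothing

**Proposition 3.** *Let $Q\subset P$ belong to $\mathcal K(R)$, let $w=h_P-h_Q$, and let $m\ge\mathcal H^d(\partial P\setminus Q)$. Then*
$$\max_{\mathbb S}w\le Cm^{1/d}.\tag{2}$$
*Moreover, for every finite signed measure $\sigma$ on $\mathbb S$, every $\tau>0$ and $1\le p\le\infty$,*
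$$\Big|\int w\,d\sigma\Big|\le C\tau\,|\sigma|(\{w>0\})+C\|\mathcal C\sigma\|_p\,\tau^{-d/p}\min\big(X^{1+d/p},X^{1/2}\big),\qquad X=m\tau^{1-d}.\tag{3}$$

*Proof.* Let $\Sigma\subset\mathbb S$ be the set of directions of the points of $P\setminus Q$. It is the radial projection of $\partial P\setminus Q$, so $\mathcal H^d(\Sigma)\le Cm$.

Let $v\in\mathbb S$ with $w(v)>0$, and choose $x\in P$ with $x\cdot v=h_P(v)$. For $s=w(v)/(4R)$, the ball $(1-s)x+sR^{-1}B$ lies in $P\setminus Q$. Hence $\mathcal H^d(\Sigma)\ge c\,w(v)^d$, which proves (2).

By Fubini's theorem and Hölder's inequality, (3) follows once we find a function $\lambda$ on $\mathbb S$ with
$$|w-\mathcal C\lambda|\le C\tau\mathbf 1_{\{w>0\}},\qquad \|\lambda\|_{p'}\le C\tau^{-d/p}\min(X^{1+d/p},X^{1/2}).\tag{4}$$

**Step 1: an adapted metric.** We use the logarithmic Laplace transform, as in Klartag [Kl] and Bubeck–Eldan [BE]. For $M\in\mathcal K(R)$ put
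$$\Lambda_M(\xi)=\log\int_Me^{\xi\cdot x}\,dx,\qquad \xi\in\mathbb R^n.$$
Its derivatives at $\xi$ are the cumulants of the log-concave random vector $Z$ with density proportional to $e^{\xi\cdot x}\mathbf 1_M(x)$.

Choose $x_0\in M$ with $\xi\cdot x_0=h_M(\xi)$. The function
$$r\mapsto r^ne^{\Lambda_M(r\xi)-rh_M(\xi)}=\int_{r(M-x_0)}e^{\xi\cdot x}\,dx$$
is nondecreasing. Differentiating at $r=1$, and using $\nabla\Lambda_M\in M$, gives
$$0\le h_M(\xi)-\xi\cdot\nabla\Lambda_M(\xi)\le n.\tag{5}$$

By Borell's lemma, a real log-concave variable $Y$ satisfies $(\mathbb E|Y|^k)^{1/k}\le C_k\mathbb E|Y|$. Apply this to $\eta\cdot(Z-\mathbb EZ)$, and to $h_M(\xi)-\xi\cdot Z$, using (5). We get
$$|D^k\Lambda_M(\xi)[\eta,\dots,\eta]|\le C_k\,D^2\Lambda_M(\xi)[\eta,\eta]^{k/2}\quad(k\ge2),\qquad D^2\Lambda_M(\xi)[\xi,\xi]\le C.\tag{6}$$

We also have
$$c(1+|\xi|)^{-2}I\le D^2\Lambda_M(\xi)\le CI.\tag{7}$$
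The upper bound is clear. For the lower bound let $|\eta|=1$ and $s=1/(2+2|\xi|)$. The maps $T_\pm x=(1-s)x\pm s\eta/R$ send $M$ into $M$, have Jacobian at least $2^{-n}$, and change $\xi\cdot x$ by at most $R$. So for every $a\in\mathbb R$,
$$\mathbb E(\eta\cdot Z-a)^2\ge c\sum_\pm\mathbb E(\eta\cdot T_\pm Z-a)^2\ge cs^2.$$

Now put $H=D^2(\Lambda_P+\Lambda_Q)$ and $|\eta|_\xi=H(\xi)[\eta,\eta]^{1/2}$. Let $\|\cdot\|_\xi$ be the induced norm on multilinear forms, and let $\mathcal E(\xi,\rho)=\{\zeta:|\zeta-\xi|_\xi\le\rho\}$. By (6) and polarization,
$$|\xi|_\xi\le C,\qquad \|D^k\Lambda_P(\xi)\|_\xi+\|D^k\Lambda_Q(\xi)\|_\xi\le C_k\quad(k\ge2).\tag{8}$$
The case $k=3$ gives $\big|\frac{d}{ds}|\eta|_{\xi+s\gamma}\big|\le C|\gamma|_{\xi+s\gamma}|\eta|_{\xi+s\gamma}$. Integrate this first for $\eta=\gamma$ and then for general $\eta$. We obtain $\rho_0=\rho_0(n)>0$ such that
$$\tfrac12|\cdot|_\xi\le|\cdot|_\zeta\le2|\cdot|_\xi\qquad\text{for }\zeta\in\mathcal E(\xi,\rho_0).\tag{9}$$

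**Step 2: smoothing and truncation.** Define the even functions
$$W(\xi)=\xi\cdot\nabla(\Lambda_P-\Lambda_Q)(\xi),\qquad U(\xi)=D^2(\Lambda_P-\Lambda_Q)(\xi)[\xi,\xi].$$
Then $\xi\cdot\nabla W=W+U$, and $|W-w|\le n$ on $\mathbb R^n$ by (5). By (8), $\|D^kU\|_\xi\le C_k$ for $k\ge0$, and $\|D^kW\|_\xi\le C_k$ for $k\ge2$.

For $|\eta|_\xi=\rho_0$, Taylor's formula and (9) give
$$-n\le W(\xi\pm\eta)\le W(\xi)\pm DW(\xi)[\eta]+C.$$
Hence
$$\|DW(\xi)\|_\xi\le C(1+|W(\xi)|).\tag{10}$$

Fix a smooth $\Phi$ with $\Phi(s)=0$ for $s\le4n$ and $\Phi(s)=s$ for $s\ge5n$. Put $E=\Phi(W)$ and
$$F=\xi\cdot\nabla E-E=\Phi'(W)\,U+\big(W\Phi'(W)-\Phi(W)\big).$$
Then $|E-w|\le C$, and $E=0$ wherever $w=0$. The support of $F$ lies in $\{W\ge4n\}\subset\{|\xi|\ge c\}$. The functions $\Phi'(s)$ and $s\Phi'(s)-\Phi(s)$ are locally constant outside $[4n,5n]$. So (10) and the chain rule give
$$\|D^kF(\xi)\|_\xi\le C_k\qquad(k\ge0).\tag{11}$$

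Fix a smooth nonincreasing $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. For $v\in\mathbb S$ we have $\frac{d}{dr}\big(E(rv)/r\big)=F(rv)/r^2$. Therefore
$$\tilde w(v):=\int_0^\infty\chi(\tau r)F(rv)\,\frac{dr}{r^2}=\int_{1/\tau}^{2/\tau}\frac{E(rv)}r\,\big(-\tau\chi'(\tau r)\big)\,dr.$$
The last integral is an average, so $|w-\tilde w|\le C\tau\mathbf 1_{\{w>0\}}$.

Write $\chi(\tau|\xi|)F=\sum_NF_N$, where $N$ runs over $2^{-j}/\tau$, $j\ge0$, and
$$F_N=\big(\chi(|\xi|/N)-\chi(2|\xi|/N)\big)F.$$
Only terms with $N\ge c$ are nonzero. By (7), each $F_N$ satisfies (11).

Normalize the Fourier transform by $F_N(\xi)=\int e^{i\xi\cdot z}\hat F_N(z)\,dz$. Since $F_N$ is even and $F_N(0)=0$, we have $F_N(\xi)=\int(\cos(\xi\cdot z)-1)\hat F_N(z)\,dz$. The identity $\int_0^\infty(1-\cos ra)\,r^{-2}dr=\frac\pi2|a|$ now gives
$$\int_0^\infty F_N(rv)\,\frac{dr}{r^2}=-\frac\pi2\int|v\cdot z|\,\hat F_N(z)\,dz=\mathcal C\lambda_N(v),\qquad \lambda_N(\theta)=-\frac\pi2\int_0^\infty\hat F_N(s\theta)\,s^n\,ds.$$
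Thus $\tilde w=\mathcal C\lambda$ with $\lambda=\sum_N\lambda_N$.

**Step 3: the cost of one ellipsoid.** Fix $N$ and a small constant $\rho\le\rho_0/10$. Choose a maximal family of points $\xi_i\in\operatorname{supp}F_N$ such that the ellipsoids $\mathcal E_i=\mathcal E(\xi_i,\rho)$ are disjoint. By (9), the ellipsoids $\mathcal E(\xi_i,5\rho)$ cover $\operatorname{supp}F_N$. By (9) and a comparison of volumes, the ellipsoids $\mathcal E(\xi_i,10\rho)$ have bounded overlap. Put
$$\beta_i(\xi)=\chi\big(|\xi-\xi_i|_{\xi_i}/(5\rho)\big),\qquad F_{N,i}=F_N\,\beta_i\prod_{j<i}(1-\beta_j).$$
Then $F_N=\sum_iF_{N,i}$.

Let $H_i=H(\xi_i)$ and $a_i=\|H_i\|^{1/2}$, using the Euclidean operator norm. By (9) and (11), the functions $y\mapsto F_{N,i}(\xi_i+H_i^{-1/2}y)$ have uniformly bounded supports and uniformly bounded derivatives of each order. Hence
$$|\hat F_{N,i}(z)|\le C(\det H_i)^{-1/2}\big(1+|H_i^{-1/2}z|\big)^{-n-2}.$$
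On the shell $N/4\le|\xi|\le4N$, inequality (7) gives
$$\|H\|^{1/2}\le CN^d(\det H)^{1/2}.\tag{12}$$
So the function $\lambda_{N,i}(\theta)=\int_0^\infty|\hat F_{N,i}(s\theta)|\,s^n\,ds$ satisfies
$$\|\lambda_{N,i}\|_1=\int|z||\hat F_{N,i}|\,dz\le Ca_i,\qquad \|\lambda_{N,i}\|_\infty\le C(\det H_i)^{-1/2}a_i^{n+1}\le Ca_i(Na_i)^d.$$
Interpolating and summing, we find
$$\|\lambda_N\|_{p'}\le C\sum_ia_i\,(Na_i)^{d/p}.\tag{13}$$

**Step 4: counting.** Recall that $W(\xi_i)\ge4n$. If $\rho$ is small enough, (10) and Taylor's formula give $W>3n$ on $\mathcal E_i$. Together with (7), this shows that
$$\mathcal E_i\subset Y_N:=\{\xi:\ N/4\le|\xi|\le4N,\ w(\xi)>2n\}.$$
Since $|\mathcal E_i|=c(\det H_i)^{-1/2}$, it follows that
$$\sum_ia_i\le C\int_{Y_N}\|H\|^{1/2}(\det H)^{1/2}\,d\xi.\tag{14}$$

Let $M=\frac12(P+Q)\subset P$. The map $y(\xi)=\frac12\nabla(\Lambda_P+\Lambda_Q)(\xi)$ is injective, takes values in $M$, and has Jacobian $2^{-n}\det H$. For $\xi\in Y_N$, inequality (5) gives
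$$\xi\cdot y(\xi)\ge h_M(\xi)-n>h_Q(\xi).$$
So $y(\xi)\in P\setminus Q$, and its direction lies in $\Sigma$. Also, its norm with respect to the unit ball $M$ lies in $[1-C/N,1]$. Polar coordinates therefore give
$$\int_{Y_N}\det H\,d\xi\le Cm/N.$$
By the divergence theorem, $\int_{|\xi|\le4N}\operatorname{tr}H\,d\xi\le CN^d$.

Put $X_N=mN^{d-1}$. Estimate (14) once by (12) and once by the Cauchy–Schwarz inequality. This gives
$$\sum_ia_i\le C\min(X_N,X_N^{1/2}).$$
In particular, using (7) again, $a_i\le C\min(1,X_N)$ for each $i$. Then (13) yields
$$\|\lambda_N\|_{p'}\le CN^{d/p}\min(X_N^{1+d/p},X_N^{1/2}).$$
As $d\ge2$, these bounds decay geometrically along $N=2^{-j}/\tau$. Summing them proves (4). ∎

## 3. The linearized Minkowski problem

In this section $K\in\mathcal K(R)$ is smooth with positive curvature. No constant depends on its smoothness or curvature. Write $h=h_K$, $S=S_K$, $dV=h\,dS$ and $\mathcal A\varphi=\nabla^2_{\mathbb S}\varphi+\varphi I$, so that $dS=\det\mathcal Ah\,dv$. Define
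$$\mathcal L\varphi=\frac1d\operatorname{tr}\big((\mathcal Ah)^{-1}\mathcal A\varphi\big),\qquad \Delta z=\mathcal L(hz)-z.$$
The operator $\mathcal L$ is elliptic and symmetric in $L^2(S)$, and $\mathcal Lh=1$. So $\Delta$, the Hilbert–Brunn–Minkowski operator, is symmetric in $L^2(V)$ and has no zeroth-order term. We use the following theorem.

**Even spectral gap** (Kolesnikov–Milman [KM, Theorem 1.1 and §1.3]). *There is $c_n>0$, independent of $K$, such that the spectrum of $-\Delta$ on even functions lies in $\{0\}\cup[1+c_n,\infty)$.*

In particular, $\Delta+1$ is invertible on smooth even functions. Let $T=(1-\Delta)^{-1}$. This operator is symmetric in $L^2(V)$, satisfies $T1=1$, and preserves nonnegativity by the maximum principle.

Call $u$ *admissible* if it is smooth and even, and
$$u\ge0,\qquad \int u\,dV=1,\qquad \Delta u\le u.$$
If $g$ is a smooth even probability density with respect to $V$, then $Tg$ is admissible. Consequently, for every smooth even $f$,
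$$\|Tf\|_\infty\le\sup_{u\text{ admissible}}\Big|\int uf\,dV\Big|.\tag{15}$$

Given an admissible $u$, put $G=hu$ and consider the Wulff shapes
$$K_t=\{x:\ x\cdot v\le h(v)+tG(v)\text{ for all }v\in\mathbb S\},\qquad t\ge0.$$
They increase continuously with $t$. Write $h_t$ and $S_t$ for their support functions and surface area measures, and set
$$\Omega_t=\{h_t<h+tG\},\qquad P_t=2K_{t/2},\qquad Q_t=K+K_t,\qquad w_t=h_{P_t}-h_{Q_t}.$$
Two classical lemmas of Aleksandrov [S, §7.5] state that
$$S_t(\Omega_t)=0,\qquad \frac{d}{dt}|K_t|=\int G\,dS_t.$$
The next lemma is a contact set estimate of Aleksandrov–Bakelman–Pucci type; compare [CC].

**Lemma 4.** *There is $t_0=t_0(n,R)\in(0,1]$ such that, for every admissible $u$ and $0<t\le t_0$:*

1. $K\subset K_t\subset2K$ *and* $S(\Omega_t)\le Ct$.
2. $Q_t\subset P_t$, $\ \{w_t>0\}\subset\Omega_t$, *and* $\mathcal H^d(\partial P_t\setminus Q_t)\le CS(\Omega_t)$.
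3. *With only finitely many nonzero terms,*
$$G=\frac{h_t-h}{t}+\sum_{s=t,\,t/2,\,t/4,\dots}\frac{w_s}{s}.\tag{16}$$
4. *If also $u+|\Delta u|\le A$ for a constant $A$, then $S(\Omega_t)\le C_At^2$.*

*Proof.* At a point $v\notin\Omega_t$, the convex function $h_t$ touches the smooth function $h+tG$ from below. Hence $\mathcal A(h+tG)(v)\ge0$, and $\nabla(h+tG)(v)$ is the only point of $K_t$ with outer normal $v$. The area formula and the arithmetic–geometric mean inequality give
$$dS_t\le\mathbf 1_{\mathbb S\setminus\Omega_t}\det\mathcal A(h+tG)\,dv\le\mathbf 1_{\mathbb S\setminus\Omega_t}(1+t\mathcal LG)^d\,dS.\tag{17}$$
Here $\mathcal LG=\Delta u+u\le2u$, and $1+t\mathcal LG\ge0$ outside $\Omega_t$.

*Part 1.* Suppose that $K_t\subset2K$. Outside $\Omega_t$ we then have $tu=h_t/h-1\le1$. So (17) gives $S_t\le3^dS$ and
$$n|K_t|=\int h_t\,dS_t\le\int_{\mathbb S\setminus\Omega_t}(1+tu)(1+2tu)^d\,dV\le n|K|-V(\Omega_t)+Ct.$$
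Thus $n|K_t\setminus K|+V(\Omega_t)\le Ct$ as long as $K_t\subset2K$. If $K_t$ meets $\partial(2K)$, then $K_t\setminus K$ contains a ball of radius $c$, as in the proof of (2). So the first such $t$, if there is one, is at least a positive constant. Take $t_0$ below that constant.

*Part 2.* Since $h+h_t\le2h+tG$, we have $Q_t\subset P_t$. For $v\notin\Omega_t$,
$$h_{Q_t}(v)\le h_{P_t}(v)\le2h(v)+tG(v)=h_{Q_t}(v).$$
Hence $w_t(v)=0$ and $v\notin\Omega_{t/2}$. So $P_t$ has exactly one point with outer normal $v$, and this point lies in $Q_t$. It follows that
$$\mathcal H^d(\partial P_t\setminus Q_t)\le S_{P_t}(\Omega_t)=2^dS_{t/2}(\Omega_t)\le6^dS(\Omega_t).$$

*Part 3.* The sum telescopes, because
$$\frac{w_s}s=\frac{h_{s/2}-h}{s/2}-\frac{h_s-h}s.$$
For small $s$ we have $\mathcal A(h+sG)>0$, and then $h_s=h+sG$.

*Part 4.* We may assume $t\le1/(2A)$. By (17), the measure $\nu_t=(1+t\mathcal LG)^dS-S_t$ is nonnegative, and $\nu_t(\mathbb S)\ge2^{-d}S(\Omega_t)$. Since $\int h\,\mathcal LG\,dS=\int G\,dS=1$, we obtain two expansions of the volume:
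$$n|K_t|=\int(h+tG)\,dS_t=n|K|+nt+O_A(t^2)-\int(h+tG)\,d\nu_t,$$
$$|K_t|=|K|+\int_0^t\!\!\int G\,dS_s\,ds=|K|+t+O_A(t^2)-\int_0^t\!\!\int G\,d\nu_s\,ds.$$
Comparing them gives $\nu_t(\mathbb S)\le C_At^2+C_A\int_0^t\nu_s(\mathbb S)\,ds$. Gronwall's inequality finishes the proof. ∎

**Lemma 5.** *If $z$ is smooth and even and $(\Delta+1)z=f$, then $\|z\|_\infty\le C\|Tf\|_\infty$.*

*Proof.* We have $Tf=(2T-1)z$. By the spectral gap, the eigenvalues of $2T-1$ on even functions are bounded away from zero. So $\|z\|_{L^2(V)}\le C\|Tf\|_\infty$.

Let $u$ be admissible. By Lemma 4 and (2), applied in $\mathcal K(4R)$,
$$\frac1s\int w_s\,dS\le Cs^{1/d}\qquad(0<s\le t_0).\tag{18}$$
Fix $t=t(n,R)$ so small that the series in (16) has $L^1(S)$ norm at most $\frac14$. The first term of (16) is bounded by $R/t$. So (15) gives
$$\|Tz\|_\infty\le C\|z\|_{L^2(V)}+\tfrac14\|z\|_\infty.$$
Insert this into $z=2Tz-Tf$ and absorb the last term. ∎

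Put $\omega_p(\varepsilon)=\varepsilon^{1/(d+d/p)}$ for $p<\infty$, and $\omega_\infty(\varepsilon)=\varepsilon^{1/d}\log(2+1/\varepsilon)$.

**Proposition 6.** *Let $z$ be smooth and even, and suppose that $(\Delta+1)z=f$ with $|f|\le1$. Let $\sigma=fS$ and $\varepsilon>0$.*

1. *If $\|\mathcal C\sigma\|_p\le\varepsilon$, then $\|z\|_\infty\le C\omega_p(\varepsilon)$.*
2. *If $\|\mathcal C\sigma\|_\infty\le\varepsilon$, then $\|z\|_{L^1(V)}\le C\varepsilon^{2/n}$.*

*Proof. Part 1.* By Lemma 5 and (15), it suffices to bound $\int uf\,dV=\int G\,d\sigma$ for admissible $u$.

Use (16) starting from $t_0$. It expresses $G$ as a sum of terms $w/t$, where $t$ runs over $2^{-j}t_0$ and the value $t_0$ occurs twice. Each $w$ is as in Proposition 3, in the class $\mathcal K(4R)$, with $m=Ct$ and $|\sigma|(\{w>0\})\le Ct$. For the first term this holds because $t_0$ is a constant.

Define $\delta$ by $\varepsilon=\delta^{d+d/p}$, and write $t=x\delta^{d-1}$. Apply (3) with $\tau=y\delta$, where $0<y\le1$. Then $X=Cxy^{1-d}$, and
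$$\frac1t\Big|\int w\,d\sigma\Big|\le C\delta\big(y+y^{-2d^2}\mu(x)\big),\qquad \mu(x)=\min(x^{d/p},x^{-1/2})\le1.$$
Choosing $y=\mu(x)^{1/(1+2d^2)}$ bounds this term by $C\delta\,\mu(x)^{1/(1+2d^2)}$.

The values of $x$ form a geometric progression. So for $p<\infty$ the sum of these bounds is at most $C\delta$.

For $p=\infty$, there are at most $C\log(2+1/\varepsilon)$ terms with $t\ge\varepsilon$, and each is at most $C\delta$. By (18), the terms with $t<\varepsilon$ contribute at most $C\varepsilon^{1/d}=C\delta$ in total.

*Part 2.* Let $g$ be smooth and even with $|g|\le1$, and let $u_0$ be the even solution of $(\Delta+1)u_0=g$. Lemma 5 gives $|u_0|\le C_0$, and so $|\Delta u_0|\le C_0+1$. Hence $u=\kappa(u_0+2C_0+1)$ is admissible for a suitable $\kappa\in[c,C]$, and $u+|\Delta u|\le C$. With $G=hu$,
$$\int zg\,dV=\int u_0f\,dV=\frac1\kappa\int G\,d\sigma-(2C_0+1)\int h\,d\sigma.$$

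Apply (3) with $P=2K$, $Q=K$ and $\tau=\varepsilon^{2/n}$. This gives $|\int h\,d\sigma|\le C\varepsilon^{2/n}$.

Decompose $G$ as in Part 1. By Lemma 4(4), we may now take $m=Ct^2$ and $|\sigma|(\{w>0\})\le Ct^2$. With $\tau=(\varepsilon/t)^{2/n}$, inequality (3) gives
$$\frac1t\Big|\int w\,d\sigma\Big|\le C\big(\tau t+\varepsilon\tau^{1-n/2}\big)\le C\varepsilon^{2/n}\,t^{1-2/n}.$$
This is summable over $t=2^{-j}t_0$, since $n\ge3$. Taking the supremum over $g$ completes the proof. ∎

## 4. Proof of Theorem 1

All quantities in the theorem are continuous in the Hausdorff metric. After enlarging $R$, we may therefore assume that $K$ and $L$ are smooth with positive curvature. We may also assume $\varepsilon_p>0$, by Aleksandrov's theorem.

For $0\le s\le1$, let $M_s$ be the origin-symmetric body with
$$S_{M_s}=(1-s)S_K+sS_L.$$
It exists and is unique by Minkowski's theorem. Since this measure has a smooth positive density, $M_s$ is smooth with positive curvature, by the regularity theorem of Nirenberg, Pogorelov and Cheng–Yau [CY].

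The bodies $M_s$ lie in $\mathcal K(R')$ for some $R'=R'(n,R)$. Indeed, $b_{M_s}\ge c$, and $|M_s|\le C$ by the isoperimetric inequality. For $0\ne x\in M_s$,
$$2|x|\,b_{M_s}(x/|x|)=\int|x\cdot v|\,dS_{M_s}(v)\le n|M_s|,$$
so $M_s\subset CB$. If $M_s$ has width $a$ in some direction, then its brightness in a perpendicular direction is at most $Ca$. Hence $a\ge c$.

The linearization of $h\mapsto\det\mathcal Ah$ is invertible between the even parts of $C^{2,1/2}(\mathbb S)$ and $C^{0,1/2}(\mathbb S)$, by the spectral gap and Schauder theory. By the implicit function theorem and uniqueness, $h=h_{M_s}$ is a $C^1$ function of $s$. Its derivative $\dot h$ satisfies
$$(n-1)(\mathcal L\dot h)\,S_{M_s}=S_L-S_K,$$
where $\mathcal L$, and below $\Delta$ and $V$, belong to $M_s$. In particular $\dot h$ is smooth.

Let $0<s<1$ and $\kappa=\min(s,1-s)$. The function $z=(n-1)\kappa\,\dot h/h$ solves $(\Delta+1)z=f$, where $fS_{M_s}=\kappa(S_L-S_K)$. Here $|f|\le1$ and $\|\mathcal C(fS_{M_s})\|_p=2\kappa\varepsilon_p$. Proposition 6 gives
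$$\|\dot h\|_\infty\le C\kappa^{-1}\omega_p(2\kappa\varepsilon_p),\qquad \int|\dot h|\,dS_{M_s}\le C\kappa^{2/n-1}\varepsilon_\infty^{2/n}.$$
Integrating the first bound over $s\in(0,1)$ gives $\|h_K-h_L\|_\infty\le C\omega_p(\varepsilon_p)$. This proves (a) and (b).

Let $\varrho$ be the radial function of $M_s$, and let $v(\theta)$ be the outer normal at $\varrho(\theta)\theta$. Then $(\dot\varrho/\varrho)(\theta)=(\dot h/h)(v(\theta))$, and the map $v$ pushes $\varrho^n\,d\theta$ forward to $V$. Therefore
$$|K\triangle L|\le\int_0^1\!\!\int_{\mathbb S}\varrho^{n-1}|\dot\varrho|\,d\theta\,ds=\int_0^1\!\!\int|\dot h|\,dS_{M_s}\,ds\le C\varepsilon_\infty^{2/n}.$$
This proves (c). ∎

## 5. Proof of Theorem 2

Put $q=n-2$. Write points as $(x,s)\in\mathbb R^d\times\mathbb R$ and unit vectors as $(a,\beta)\in\mathbb R^d\times\mathbb R$. We compute brightness from the formula $b_K(\theta)=\frac12\int_{\partial K}|\theta\cdot\nu|\,d\mathcal H^d$, where $\nu$ is the outer unit normal.

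### A cylinder with rounded edges

Fix a smooth convex radial function $\varphi$ on $\mathbb R^q$ that is strictly convex on $|y|\le\frac14$ and equals $|y|-\frac12$ for $|y|\ge\frac14$. The function $J=\det D^2\varphi$ is smooth and supported in $|y|\le\frac14$. On that ball $-\frac12\le\varphi\le-\frac14$. For $\zeta\in\mathbb R^q$ and $r\ge0$ put
$$\Gamma(\zeta,r)=\max_{|y|\le1/2}\big(\zeta\cdot y-r\varphi(y)\big).$$
This function is convex, $1$-homogeneous and nondecreasing in $r$. It equals $|\zeta|/2$ for $|\zeta|\ge r$. For $|\zeta|<r$ the maximizer is the unique $y$ with $\zeta=r\nabla\varphi(y)$, and there
$$\nabla\Gamma=(y,-\varphi(y)),\qquad d\zeta=r^qJ(y)\,dy.$$

Let $c\le\ell\le1$. Let $r_1,r_2$ be even convex functions on $[-\ell,\ell]$ with $0<r_j\le C\delta$ and $|r_j'|\le C$. Define
$$Z(r_1,r_2)=\big\{(x,s):\ |s|\le\ell,\quad |x_j|+\Gamma(x^{(j)},r_j(s))\le1\ \text{ for }j=1,2\big\},$$
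where $x^{(j)}\in\mathbb R^q$ is $x$ with its $j$-th coordinate deleted. For small $\delta$ this body lies in $\mathcal K(R)$ with $R=R(n)$. It differs from the cylinder $Z(0,0)$ only where $x$ is within $C\delta$ of $\pm e_1$ or $\pm e_2$. Near $x=\pm e_j$, only the $j$-th of the two constraints involving $\Gamma$ can be active. We take
$$K=Z(r_1,r_2),\qquad L=Z(r_2,r_1).$$

The point $\big((1-\Gamma(0,r_1(s)))e_1,s\big)$ lies in $K$. The first constraint function of $L$ is $C$-Lipschitz, and at this point it equals $1+|\varphi(0)|(r_2(s)-r_1(s))$. Exchanging the roles of $K$ and $L$ as needed, we get
$$\delta_H(K,L)\ge c\max|r_1-r_2|.\tag{19}$$

The rounded part near $e_j$ is the graph $x_j=1-\Gamma(x^{(j)},r_j(s))$ over $|x^{(j)}|<r_j(s)$. On it,
$$|(a,\beta)\cdot\nu|\,d\mathcal H^d=\big|a_j+a^{(j)}\cdot y-\beta r_j'(s)\varphi(y)\big|\,r_j(s)^qJ(y)\,dy\,ds.$$
The part of the cylinder that it replaces contributes $\gamma_j(a)\,r_j(s)^q\,ds$, where $\gamma_j$ is a $1$-homogeneous function of $a$ alone. The part near $-e_j$ contributes equally, by symmetry. The end facets of $K$ and $L$ have equal areas. Put
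$$\Psi_j(t)=\sum_\pm\int\big|a_j+a^{(j)}\cdot y\pm t\varphi(y)\big|J(y)\,dy-2\gamma_j(a),\qquad \Theta_a=\Psi_1-\Psi_2.$$
Then
$$(b_K-b_L)(a,\beta)=\int_0^\ell\big[r_1^q\,\Theta_a(\beta r_1')-r_2^q\,\Theta_a(\beta r_2')\big]\,ds.\tag{20}$$

The function $\Theta_a$ has three properties.

* (i) It is even and $C$-Lipschitz.
* (ii) It is constant for $|t|\ge8|a|$.
* (iii) If $a\neq0$, it is smooth for $|t|\le c|a|$, with $|\Theta_a^{(k)}|\le C_k|a|^{1-k}$ for $k\ge1$.

Property (i) is clear. Property (ii) follows from the identity $|A+A'|+|A-A'|=2\max(|A|,|A'|)$.

For (iii), homogeneity reduces us to $|a|=1$. For $|t|\le c$, the functions $y\mapsto a_j+a^{(j)}\cdot y\pm t\varphi(y)$ have no critical zero in $|y|\le\frac12$. Locally, each of them either has constant sign or can be used as a coordinate. Since $J$ is smooth, a partition of unity shows that the integrals are smooth in $(a,t)$. Compactness gives uniform bounds.

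### Part (a)

Fix an $(n+2)$-dimensional space of even polynomials vanishing at $1$. Let $\mathcal G$ be its unit sphere in the $C^2[-1,1]$ norm. Take $\ell=1$ and
$$r_1=\delta(2+s^2+g),\qquad r_2=\delta(2+s^2-g),\qquad g\in\mathcal G.$$
By the Borsuk–Ulam theorem, we can choose $g$ so that
$$\int_0^1\big[r_1^q(r_1')^i-r_2^q(r_2')^i\big]\,ds=0,\qquad i=0,\dots,n,\tag{21}$$
because these $n+1$ integrals are odd continuous functions of $g$. All norms on a finite-dimensional space are equivalent, so (19) gives $\delta_H(K,L)\ge c\delta$.

By (21), we may subtract any polynomial of degree at most $n$ from $\Theta_a$ in (20). Subtracting $\Theta_a(0)$ and using (i) gives $|b_K-b_L|\le C\delta^d$. If $|a|\ge C\delta$, we subtract the Taylor polynomial of degree $n$ and use (iii). Together these give
$$|(b_K-b_L)(a,\beta)|\le C\delta^d(1+|a|/\delta)^{-n}.$$
Since $a\in\mathbb R^d$ and $np>d$, integration yields $\varepsilon_p\le C\delta^{d+d/p}$.

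### Part (b)

Put $\kappa=\log(1+1/\delta)$. For $0\le u\le1$ let
$$\vartheta(u)=\frac{\delta}{\kappa(1+\delta-u)},\qquad I(u)=\frac1\delta\int_0^u\vartheta.$$
Then $\vartheta$ is increasing, $\vartheta\le1/\kappa$, and $I(1)=1$. For $j=1,2$, define the graph of $r_j$ over $s\ge0$ parametrically by
$$r_j=\delta\big(c_j+j\,d\,I(u)\big)^{1/d},\qquad s=s_j(u)=\int_0^u\big(c_j+j\,d\,I\big)^{-q/d}.$$

Take $c_1=d+1$. We have $s_2(1)\ge s_1(1)$ when $c_2=1$, and $s_2(1)\le s_1(1)$ when $c_2=d+1$. So we can choose $c_2\in[1,d+1]$ with $s_1(1)=s_2(1)=:\ell$, and then $c\le\ell\le1$. By construction,
$$r_j'(s_j(u))=j\,\vartheta(u),\qquad r_j^q\,ds=\delta^q\,du.$$
Hence the even extensions of $r_1$ and $r_2$ are convex and have bounded slopes.

The function $r_2^d-r_1^d$ increases by $(n-1)\delta^d$ between $s=0$ and $s=\ell$. Since $r_j\le C\delta$, inequality (19) gives $\delta_H(K,L)\ge c\delta$.

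We have $du=(\delta/\kappa)\,\vartheta^{-2}d\vartheta$. So (20) gives
$$|(b_K-b_L)(a,\beta)|=\delta^q\Big|\int_0^1\big[\Theta_a(\beta\vartheta)-\Theta_a(2\beta\vartheta)\big]\,du\Big|\le\frac{\delta^d}\kappa\int_0^\infty|\Theta_a(t)-\Theta_a(2t)|\,\frac{dt}{t^2}.$$
By (ii), the last integrand vanishes for $t\ge8|a|$. By (i) and (iii), $|\Theta_a(t)-\Theta_a(2t)|\le Ct^2/|a|$ for $0<t<8|a|$. So the integral is at most $C$, and $\varepsilon_\infty\le C\delta^d/\kappa$.

### Part (c)

Now let $K$ and $L$ be the bodies of revolution $\{|s|\le1,\ |x|\le r_j(s)\}$, $j=1,2$, with the concave profiles
$$r_1=2-|s|-\delta(s^2+g),\qquad r_2=2-|s|-\delta(s^2-g).$$
For each $\delta$, choose $g\in\mathcal G$ by the Borsuk–Ulam theorem so that (21) holds for these profiles. Then
$$|K\triangle L|\ge c\delta\|g\|_{L^1}\ge c\delta.$$

The end facets of $K$ and $L$ coincide. So (20) holds with $\ell=1$ and with $\Theta_a$ replaced by
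$$\Psi_a(t)=\int_{S^{q}}|a\cdot\omega-t|\,d\omega.$$
On $(0,1)$ we have $|r_j'+1|\le3\delta$. We claim that on the interval $|t+1|\le3\delta$, the function $t\mapsto\Psi_a(\beta t)$ is within $C\delta^{n/2}$ of a polynomial of degree at most $n$.

If $|\beta|\ge2|a|$, this function is linear there. Otherwise $|a|\ge1/\sqrt5$, and $\Psi_a(\beta t)=|a|\,\psi(\beta t/|a|)$, where
$$\psi''(t)=c\,(1-t^2)^{(n-4)/2}\,\mathbf 1_{\{|t|<1\}}.$$
Thus $\psi\in C^{k,\gamma}$ with $k+\gamma=n/2$ and $\gamma\in\{\frac12,1\}$. Taylor's formula proves the claim.

By (20) and (21), $\varepsilon_\infty\le C\delta^{n/2}$. This completes the proof of Theorem 2. ∎
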